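# Shadows of the Birkhoff polytope are subexponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar projection of the $n\times n$ Birkhoff polytope has at most $n^{O(\sqrt n)}$ vertices. Hence the parametric assignment problem has at most $n^{O(\sqrt n)}$ breakpoints, for arbitrary real costs. The best previous upper bound was $2^{O(n)}$. The method extends to higher-dimensional projections, non-bipartite perfect matchings, matroid intersection, closures and minimum cuts. For closures and minimum cuts, the square root in the exponent is optimal.

## 1. Introduction

For a polytope $P$, let $\sigma_d(P)$ be the largest number of vertices of a linear image of $P$ in $\mathbb R^d$. The number $\sigma_2(P)$ is the *shadow complexity* of $P$. Up to a constant factor, it is the largest number of linear pieces of a function $\lambda\mapsto\min_{x\in P}(c_0+\lambda c_1)\cdot x$. Logarithms are to base 2.

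### Previous results

Let $\mathrm{DS}_n$ be the Birkhoff polytope, the convex hull of the perfect matchings of $K_{n,n}$. Hrubeš and Yehudayoff [HY] showed that
$$n^{\Omega(\log n)}\le\sigma_2(\mathrm{DS}_n)\le 2^{O(n)}$$
and asked for the true growth. The lower bound comes from Carstensen's bound for parametric shortest paths [C1]; see also [MS, GR]. A polynomial bound was recently proved for the special projections that arise from rotations of planar point sets [BCS]. For arbitrary projections, to my knowledge, it has remained open whether exponentially many vertices can occur. I also know of no subexponential bound for non-bipartite matching or matroid intersection. See [NRTW] for a survey of parametric problems.

Parametric minimum cut can have exponentially many solutions in the number of nodes. Carstensen [C2] showed this for one parameter. Allman, Lo and McCormick [ALM] showed it for two source-sink monotone parameters. These examples give $2^{\Omega(\sqrt m)}$ cuts with $m$ arcs. For the related parametric closure problem, Eppstein [Ep] proved polynomial bounds for special posets and left open any nontrivial upper bound for general posets.

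### New results

**Theorem 1.** For $n\ge2$ and all $d\ge 1$,
$$\sigma_2(\mathrm{DS}_n)\le n^{O(\sqrt n)},\qquad \sigma_d(\mathrm{DS}_n)\le 2^{O(\sqrt{dn}\,\log^{3/2}n)}.$$

**Theorem 2.**

(a) If $P$ is the perfect matching polytope of a graph on $n\ge4$ vertices, then
$$\sigma_2(P)\le2^{O(\sqrt n\log^{3/2}n)},\qquad \sigma_d(P)\le2^{O(\sqrt{dn}\,\log^2n)}.$$

(b) If $P$ is the common base polytope of two matroids of rank $r\ge2$ on $m$ elements, then
$$\sigma_2(P)\le m^{O(\sqrt{r\log r})},\qquad \sigma_d(P)\le m^{O(\sqrt{dr}\,\log r)}.$$

The constants in Theorems 1 and 2 are absolute.

The *closure polytope* of a digraph $D=(V,A)$ is
$$C(D)=\{x\in[0,1]^V: x_u\le x_v\text{ for all }uv\in A\}.$$
Its vertices are 0/1 vectors. Acyclic digraphs give the order polytopes of posets.

**Theorem 3.** Fix $d\ge2$ and $k\ge 1$.

(a) Every digraph on $n$ vertices has $\sigma_d(C(D))\le2^{O(\sqrt{n\log n})}$. If its maximum degree is at most 3, then $\sigma_d(C(D))\le2^{O(\sqrt n)}$.

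(b) There are acyclic digraphs, and also digraphs of maximum degree 3, with $\sigma_2(C(D))\ge2^{\Omega(\sqrt n)}$.

(c) Suppose a network has $m$ arcs whose capacities are affine in $k$ parameters. At most $2^{O(\sqrt m)}$ cuts are the unique minimum $s$–$t$ cut at some parameter point where all capacities are nonnegative.

Part (b) is a form of the known lower bounds, included to show sharpness. Part (c) matches [C2, ALM] up to the constant in the exponent.

Theorem 1 rules out exponential shadows of the Birkhoff polytope. It does not determine their exact growth: the gap between $n^{\Omega(\log n)}$ and $n^{O(\sqrt n)}$ remains.

The vertices of a planar shadow can be listed with $O(1)$ linear optimizations per vertex [ES]. So any quasiconcave function of two linear costs can be minimized over all assignments using $n^{O(\sqrt n)}$ assignment computations and function evaluations.

### The idea

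The construction in [ALM] repeatedly places two rescaled copies of an instance in two small parameter boxes. For the copies to survive, each new node is joined to the earlier nodes by arcs that cancel the shift in the parameters. The $t$-th doubling thus costs about $t$ arcs, and $t$ doublings cost about $t^2$.

Our upper bounds show that such a price is unavoidable. We cut the parameter space into cells in which all short vectors have almost constant cost ratios. Rescaling inside a cell shows that the optimum can change there only through a long cancellation (Lemma 5). A long cancellation in turn lets us split the instance cheaply.

Lemma 5 is a robust version of an observation of Fenner, Gurjar and Thierauf [FGT]: every cycle in the union of the optimal bipartite perfect matchings has alternating cost zero. Lemma 7 is the standard region-growing argument [Aw, LR]. The descriptions of faces in Sections 5 and 6, and the weighting of odd sets by their size, follow [ST, GT].

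## 2. Cells and rigidity

Fix a ground set $E$ of size $m$. For $E'\subseteq E$, regard $\mathbb R^{E'}$ as a subspace of $\mathbb R^E$. We identify sets with their indicator vectors.

A nonempty polytope $P\subseteq\mathbb R^{E'}$ is *admissible* if it has 0/1 vertices and comes with a description by inequalities $\alpha\cdot x\le b$, where $\alpha\in\{0,\pm1\}^{E'}$ and $b\in\mathbb Z$. An equation counts as two inequalities.

For $\Gamma\subseteq\mathbb R^E$, let $Y_\Gamma(P)$ be the set of vertices that are the unique minimizer over $P$ of some cost $c\in\Gamma$.

**Lemma 4.** $\sigma_d(P)$ is the maximum of $|Y_W(P)|$ over subspaces $W$ of dimension at most $d$.

*Proof.* If $W$ is the row space of a linear map $\pi$, the members of $Y_W(P)$ map to distinct vertices of $\pi(P)$.

Conversely, let $\pi(P)$ have vertices $u_1,\dots,u_N$. Choose $\theta_i\ne0$ uniquely minimized over $\pi(P)$ at $u_i$. For $\pi'$ close enough to $\pi$, every vertex $x$ of $P$ minimizing $\theta_i\cdot\pi'x$ satisfies $\pi x=u_i$. Choose such a $\pi'$ outside the finitely many hyperplanes $\theta_i\cdot\pi'(x-x')=0$, where $x\ne x'$ are vertices of $P$. The $N$ minimizers are then unique and distinct. Take $W$ to be the row space of $\pi'$. ∎

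Fix a subspace $W$ of dimension at most $d$ and an integer $\ell\ge1$. A *test set* is a set $Z=-Z\subseteq\mathbb Z^E$ that contains the unit vectors and satisfies $\|z\|_1\le\ell$ for all $z\in Z$. Put
$$Q=3m(m+1)\ell+1.$$
Partition $W$ into *cells* according to the signs ($+$, $0$ or $-$) of all the linear forms
$$c\mapsto c\cdot(Qz-jz'),\qquad z,z'\in Z,\quad j\in\mathbb Z,\quad |j|\le Q. \tag{1}$$
Each cell is closed under multiplication by positive scalars.

Any $q$ linear forms in dimension $d$ have at most $(2q+1)^d$ sign vectors. This follows from the usual recurrence $f(q,d)\le f(q-1,d)+2f(q-1,d-1)$. Therefore
$$\log(\text{number of cells})=O\big(d\log(Q|Z|)\big). \tag{2}$$

Except in Section 7, $Z$ consists of all integer vectors with $\|z\|_1\le\ell$. Then $|Z|\le(2m+1)^\ell$, and
$$\log(\text{number of cells})=O(d\ell\log(2m)). \tag{3}$$

From now on fix a cell $\Gamma$ and write $Y(P)=Y_\Gamma(P)$. For an admissible $P\subseteq \mathbb R^{E'}$, define
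$$L(P)=\{z\in\mathbb R^{E'}:\ \alpha\cdot z=0\text{ for every defining inequality that is tight on all of }Y(P)\}.$$

**Lemma 5 (rigidity).** Suppose every difference of two members of $Y(P)$ is a sum of at most $3m$ vectors from $Z\cap L(P)$. Then $|Y(P)|\le1$.

*Proof.* Write $Y=Y(P)$ and $L=L(P)$, and suppose $|Y|\ge2$. For each $y\in Y$ choose $c_y\in\Gamma$ uniquely minimized at $y$. Fix $y_0\in Y$ and put $c=c_{y_0}$.

*Rescaling.* Let $z^*$ maximize $c\cdot z$ over $Z\cap L$. Since $c\cdot(y-y_0)>0$ for $y\ne y_0$, the hypothesis gives $c\cdot z^*>0$. By (1) with $j=0$, also $c_y\cdot z^*>0$ for all $y$. Rescale each $c_y$, including $c$, so that $c_y\cdot z^*=1$.

For $z\in Z\cap L$ we now have $|c\cdot z|\le1$. Choose an integer $j$ with $-Q\le j<Q$ and
$$j/Q\le c\cdot z\le(j+1)/Q.$$
By (1) with $z'=z^*$, the same two inequalities hold for $c_y\cdot z$. Thus $|(c-c_y)\cdot z|\le1/Q$. The hypothesis gives, for all $y\in Y$,
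$$c\cdot(y-y_0)\le c_y\cdot(y-y_0)+\frac{3m}Q\le\frac{3m}Q. \tag{4}$$

*Averaging.* Let $\bar y$ be the average of a maximal affinely independent subset of $Y$. This subset has at most $m+1$ points. A defining inequality that is not tight on all of $Y$ has slack at least 1 at one of these points. It therefore has slack at least $1/(m+1)$ at $\bar y$. For such an inequality, $|\alpha\cdot z^*|\le\ell$. For every other defining inequality, $\alpha\cdot z^*=0$. Hence
$$x=\bar y-\frac{z^*}{(m+1)\ell}\in P.$$
By (4),
$$c\cdot(x-y_0)\le\frac{3m}{Q}-\frac1{(m+1)\ell}<0.$$
This contradicts the optimality of $y_0$. ∎

## 3. Two counting lemmas

Let $\mathcal F$ be a family of admissible polytopes, each with a positive integer *size*, and let $\beta>0$. A member $P$ of size $s$ *splits at rate $\beta$* if, for some integer $1\le a\le s$, the set $Y(P)$ is covered by at most $2^{\beta a}$ faces of $P$ of the form
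$$\{\text{point}\}\times P_1\times\dots\times P_k\qquad(k\ge0).$$
Here the factors use disjoint sets of coordinates, each $P_i$ belongs to $\mathcal F$, and their sizes satisfy $\sum_i s_i\le s$ and $s_i\le s-a$.

**Lemma 6.** Suppose every $P\in\mathcal F$ with $|Y(P)|\ge2$ splits at rate $\beta$. Then every $P\in\mathcal F$ of size $s$ satisfies

1. $|Y(P)|\le2^{\beta s\log(2s)}$;
2. $|Y(P)|\le s\,2^{\beta s}$, if $\dim W\le2$.

*Proof.* Use induction on $s$. We may assume $|Y(P)|\ge2$. Let $F$ be one of the covering faces. If $y\in Y(P)\cap F$ uniquely minimizes $c\in\Gamma$, then its $i$-th factor uniquely minimizes $c$ over $P_i$. So that factor lies in $Y(P_i)$.

(1) We have $|Y(P)\cap F|\le\prod_i|Y(P_i)|$. If $k\ge1$, then
$$\sum_i s_i\log(2s_i)\le s\log(2(s-a))\le s\log(2s)-a.$$
The bound by $s\log(2s)-a$ also holds for the empty sum. By induction, $F$ contains at most $2^{\beta(s\log(2s)-a)}$ members of $Y(P)$. Sum over the faces.

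(2) Since $|Y(P)|\ge 2$, the cell contains a nonzero vector. The unit vectors belong to $Z$, so some coordinate $c_e$ has constant nonzero sign on $\Gamma$. For each member of $Y(P)\cap F$, choose a cost in $\Gamma$ that it uniquely minimizes, scaled so that $|c_e|=1$. These costs lie on a line. List them in order.

The costs for which a given vertex of $P_i$ is the unique minimizer form a convex set. Along the list, the $i$-th factor therefore changes at most $|Y(P_i)|-1$ times. Some factor changes at every step. Hence
$$|Y(P)\cap F|\le\max\Big\{1,\sum_i|Y(P_i)|\Big\}\le s\,2^{\beta(s-a)}.$$
Sum over the faces. ∎

For $N\ge2$ and $0<\varepsilon\le1$, put
$$h_0(N,\varepsilon)=\lceil2+2\varepsilon^{-1}\log N\rceil.$$

**Lemma 7 (thin layer).** Let $t_1,\dots,t_h$ be positive integers with sum at most $N$. Put $A_i=\sum_{j<i}t_j$ and $B_i=\sum_{j>i}t_j$. If $h>h_0(N,\varepsilon)$, then $t_i\le\varepsilon\min(A_i,B_i)$ for some $i$.

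*Proof.* Suppose not. The indices with $A_i\le B_i$ form an initial segment $1,\dots,p$. For these indices $A_{i+1}>(1+\varepsilon)A_i$. Since $A_2\ge1$,
$$N\ge A_{p+1}\ge(1+\varepsilon)^{p-1}\ge2^{\varepsilon(p-1)}.$$
So $p\le1+\varepsilon^{-1}\log N$. The same argument from the other end gives $h-p\le1+\varepsilon^{-1}\log N$. Thus $h\le h_0$, a contradiction. ∎

## 4. The Birkhoff polytope: proof of Theorem 1

Let $E=E(K_{n,n})$. Let $\mathcal F$ consist of the nonempty perfect matching polytopes of subgraphs $G$ of $K_{n,n}$, with size $|V(G)|$. They are described by $x\ge0$ and $x(\delta(v))=1$, so they are admissible. Put $h_0=h_0(2n,\varepsilon)$ and $\ell=2h_0$.

**Claim.** Every $P\in\mathcal F$ with $|Y(P)|\ge2$ splits at rate $\varepsilon$.

Let $P$ come from a graph $G$ on $s$ vertices. Let $H$ be the spanning subgraph formed by the union of the matchings in $Y(P)$. Then $L(P)$ consists of the vectors supported on $E(H)$ whose sum at each vertex is zero.

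*Case 1: $H$ is disconnected.* The face given by $x_e=0$ for $e\notin E(H)$ contains $Y(P)$. It is the product of the perfect matching polytopes of the components of $H$. This is a split with $a=1$.

For connected $H$, take a breadth-first search tree with layers $V_1,\dots,V_h$.

*Case 2: $H$ is connected and $h\le h_0$.* Each non-tree edge $e$ closes an even cycle of length at most $2h_0$ with the tree. Give this cycle alternating signs, with $+1$ on $e$. The resulting vector $z_e$ lies in $Z\cap L(P)$.

Let $w=y-y'$ with $y,y'\in Y(P)$. The vector $w-\sum_e w(e)z_e$, with the sum over non-tree edges, is supported on the tree and has sum zero at every vertex. Removing leaves one at a time shows that it is zero. Since $w(e)\in\{0,\pm1\}$, the vector $w$ is a sum of at most $m$ members of $Z\cap L(P)$. By Lemma 5, this case cannot occur.

*Case 3: $H$ is connected and $h>h_0$.* Write $V_{<i}$ and $V_{>i}$ for the unions of the layers before and after $V_i$. By Lemma 7, some $i$ satisfies
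$$|V_i|\le\varepsilon a,\qquad\text{where } a=\min(|V_{<i}|,|V_{>i}|).$$
Since $H$ is bipartite, each edge of $H$ joins consecutive layers. Classify the matchings in $Y(P)$ by the set $T\subseteq V_i$ of vertices matched into $V_{i-1}$. There are at most $2^{\varepsilon a}$ classes.

The class of $T$ lies in the product of the perfect matching polytopes of
$$H[V_{<i}\cup T]\quad\text{and}\quad H[V_{>i}\cup(V_i\setminus T)].$$
This product is a face of $P$, obtained by setting all other edges to zero. Each of the two graphs has at most $s-a$ vertices. This proves the claim.

The set $Y_W(\mathrm{DS}_n)$ is the union of the sets $Y_\Gamma(\mathrm{DS}_n)$ over all cells. Lemma 4, Lemma 6 and (3) now give
$$\log\sigma_2(\mathrm{DS}_n)=O\Big(\frac{\log^2n}{\varepsilon}+\varepsilon n\Big),\qquad
\log\sigma_d(\mathrm{DS}_n)=O\Big(\frac{d\log^2n}{\varepsilon}+\varepsilon n\log n\Big).$$
For the first bound take $\varepsilon=\min\{1,(\log n)/\sqrt n\}$. For the second take $\varepsilon=\sqrt{d\log n/n}$. If this exceeds 1, the trivial bound $n!$ suffices. ∎

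## 5. General matchings: proof of Theorem 2(a)

We use two standard facts.

* The perfect matching polytope is described by $x\ge0$, $x(\delta(v))=1$, and $x(\delta(U))\ge1$ for odd vertex sets $U$ [E1].
* For any nonempty face, there is a laminar family of tight odd sets, containing all singletons, whose cut vectors span the cut vectors of all tight odd sets. Here cut vectors are restricted to the edges used by the face [ELP, ST].

Let $E=E(K_n)$, so $m\ge n$. Let $\mathcal F$ consist of the nonempty perfect matching polytopes of subgraphs of $K_n$, with size the number of vertices. Put $h_0=h_0(n,\varepsilon)$ and $\ell=4h_0$. We show that every $P\in\mathcal F$ with $|Y(P)|\ge2$ splits at rate $2\varepsilon\log n$.

Let $P$ have size $s$, and let $H$ be the union of the matchings in $Y=Y(P)$. If $H$ is disconnected, split as in Case 1 above. Assume that $H$ is connected.

**Contracting tight sets.** Apply the second fact to the smallest face containing $Y$. It gives a laminar family $\mathcal L$ with
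$$L(P)=\{z\in\mathbb R^{E(H)}:z(\delta(T))=0\text{ for all }T\in\mathcal L\}.$$
Replace every member larger than $s/2$ by its complement. This changes no cut. The family remains laminar: any two members are nested, disjoint or cover all vertices, and two sets of size at most $s/2$ that cover all vertices are disjoint.

Call the maximal members of $\mathcal L$ *nodes*. They partition the vertices. Contracting them and discarding loops gives a connected multigraph $\bar H$. Every $M\in Y$ has exactly one edge leaving each node, so it induces a perfect matching $\bar M$ of $\bar H$. Write $M[U]$ for the set of edges of $M$ inside $U$.

**Lifting.** For each edge $e=UU'$ of $\bar H$, choose $M_e\in Y$ containing $e$, and put
$$\hat e=e+M_e[U]+M_e[U'].$$
Then $\|\hat e\|_1=(|U|+|U'|)/2$. If $T\in\mathcal L$ lies in $U$ or $U'$, then $\hat e(\delta(T))=|M_e\cap\delta(T)|=1$. For every other $T\in\mathcal L$ we have $\hat e(\delta(T))=0$.

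Extend $e\mapsto\hat e$ linearly. It follows that a vector on $\bar H$ with sum zero at every node lifts to a vector in $L(P)$.

**Levels.** Fix a root node $R$. Let $D(U)$ be the minimum total size of the nodes on an $R$–$U$ path in $\bar H$, counting both ends. Fix a corresponding shortest-path tree. Say that $U$ *occupies* the levels
$$D(U)-|U|+1,\ \dots,\ D(U).$$
Let $h=\max_U D(U)$, and let $t_i$ be the number of nodes occupying level $i$. The nodes on a tree path from the root occupy consecutive intervals. So $t_1,\dots,t_h$ are positive, and their sum is $s$.

**The case $h\le h_0$ cannot occur.** For a non-tree edge $e=UU'$, walk from $R$ to $U$ in the tree, cross $e$, and return to $R$ in the tree. Sum the edges of this walk with alternating signs, giving $e$ the sign $+1$. Call the result $z_e$. Its sum is zero at every node other than $R$, and is $0$ or $\pm2$ at $R$. Its lift has $\ell_1$-norm at most $D(U)+D(U')\le2h$.

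Let $M,M'\in Y$ and $w=\bar M-\bar M'$. Removing non-root leaves, as in Section 4, shows that $w=\sum_e w(e)z_e$. This sum has at most $n$ nonzero terms. Their sums at $R$ add up to zero, so the terms with sum $+2$ can be paired with those with sum $-2$. After pairing, the lift $\hat w$ is a sum of at most $n$ integer vectors in $L(P)$, each of norm at most $4h$.

It remains to compare a matching with its lift. The difference between $M$ and the lift of $\bar M$ is
$$\sum_U\big(M[U]-M_{e(U)}[U]\big),$$
where $e(U)$ is the edge of $M$ leaving $U$. Each summand has norm at most $|U|\le h$. Each also lies in $L(P)$, because both $M[U]+e(U)$ and $M_{e(U)}[U]+e(U)$ cross every member of $\mathcal L$ inside $U$ exactly once. The same holds for $M'$.

Thus $M-M'$ is a sum of at most $3n\le3m$ vectors from $Z\cap L(P)$. This contradicts Lemma 5.

**The case $h>h_0$.** Lemma 7 gives a level $i$ with $t_i\le\varepsilon a$, where $a=\min(A_i,B_i)\le s/2$. Let $V_<$ and $V_>$ be the unions of the nodes lying wholly below and wholly above level $i$. Adjacent nodes satisfy $D(U')-|U'|\le D(U)$, so no edge of $H$ joins $V_<$ to $V_>$.

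Classify the matchings in $Y$ by their edges leaving the $t_i$ nodes at level $i$. There are at most $n^{2t_i}\le2^{2\varepsilon a\log n}$ classes. For one class, set the chosen edges to 1. Set all other edges leaving these nodes, and all edges outside $H$, to 0.

The resulting face is a point times a product of perfect matching polytopes. Their graphs are induced by $V_<$, by $V_>$, and by the individual nodes at level $i$, after removing the ends of the chosen edges. Each has at most $s-a$ vertices, since
$$|V_<|\le A_i\le s-a,\qquad |V_>|\le B_i\le s-a,\qquad |U|\le s/2\le s-a.$$
This is the required split.

As before, we obtain
$$\log\sigma_2=O\Big(\frac{\log^2n}\varepsilon+\varepsilon n\log n\Big),\qquad
\log\sigma_d=O\Big(\frac{d\log^2n}\varepsilon+\varepsilon n\log^2n\Big).$$
Take $\varepsilon=\sqrt{\log n/n}$ and $\varepsilon=\sqrt{d/n}$, respectively. For $d>n$, use the trivial bound $n^n$. ∎

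## 6. Matroid intersection: proof of Theorem 2(b)

Consider two matroids of rank $s$ on $E'$, with rank functions $\rho_1,\rho_2$. By Edmonds [E2], their common base polytope is
$$\{x\ge0:\ x(E')=s,\quad x(S)\le\rho_j(S)\text{ for all }S\subseteq E',\ j=1,2\}.$$
Let $\mathcal F$ consist of the nonempty such polytopes with $E'\subseteq E$ and $1\le s\le r$. The size is $s$. Put $h_0=h_0(2r,\varepsilon)$ and $\ell=2h_0$. We show that every $P\in\mathcal F$ with $|Y(P)|\ge2$ splits at rate $2\varepsilon\log m$.

**Blocks.** Let $E_Y$ be the union of the bases in $Y=Y(P)$. Let $\mathcal M$ be either of the two matroids, with rank function $\rho$. Call $S$ *tight* if $|B\cap S|=\rho(S)$ for every $B\in Y$. By submodularity, tight sets are closed under union and intersection. The sets $\emptyset$ and $E_Y$ are tight.

Choose a maximal chain of tight sets
$$\emptyset=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_k=E_Y,$$
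and call the sets $C=S_j\setminus S_{j-1}$ *blocks*. For every tight $S$, the set $S\cap E_Y$ is a union of blocks. Otherwise some $S_{j-1}\cup(S\cap S_j)$ would refine the chain.

Give the block $C=S_j\setminus S_{j-1}$ the matroid $(\mathcal M|S_j)/S_{j-1}$, and let $\omega(C)$ be its rank. Every $B\in Y$ has exactly $\omega(C)$ elements in $C$, so $\omega(C)\ge1$. The bases of $\mathcal M$ that meet each $S_j$ in $\rho(S_j)$ elements are exactly the unions of bases of the block matroids.

Make both chains tight. This defines a face $F$ of $P$ containing $Y$. It is the common base polytope of the two direct sums of block matroids.

Form a bipartite multigraph $H$ whose two sides are the blocks of the two matroids. Each element of $E_Y$ is an edge joining its two blocks. Every vector on $E_Y$ with sum zero at each vertex of $H$ belongs to $L(P)$.

**Splitting.** If $H$ is disconnected, then $F$ is a product over its components, each of positive rank. This is a split with $a=1$.

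Otherwise take breadth-first layers of $H$. If there are at most $h_0$ layers, the argument of Case 2 in Section 4 applies unchanged and contradicts Lemma 5.

So there are more than $h_0$ layers. Let $t_i$ be the sum of $\omega(C)$ over layer $i$. Then $\sum_i t_i=2s$. By Lemma 7, some $i$ has $t_i\le\varepsilon b$, where $b=\min(A_i,B_i)$. Put $a=\lceil b/2\rceil$.

Let $E_i$ be the set of edges of $H$ incident with layer $i$. The blocks in one layer are disjoint, so each $B\in Y$ has exactly $t_i$ elements in $E_i$. Hence $B\cap E_i$ takes at most $m^{t_i}\le2^{2\varepsilon a\log m}$ values.

Fix one value that occurs. In each block outside layer $i$, contract the chosen elements of $E_i$ and delete the others. The corresponding face of $F$ is a point times two common base polytopes, one from the layers below $i$ and one from those above. A factor of rank zero is absorbed into the point.

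If the lower factor has rank $s'$, each element of one of its common bases is counted in two blocks below layer $i$. Therefore $2s'\le A_i\le2s-b$, and so $s'\le s-a$. The upper factor is symmetric, and the two ranks sum to at most $s$. This is the required split.

We obtain
$$\log\sigma_2=O\Big(\Big(\frac{\log r}\varepsilon+\varepsilon r\Big)\log m\Big),\qquad
\log\sigma_d=O\Big(\Big(\frac d\varepsilon+\varepsilon r\Big)\log r\log m\Big).$$
Take $\varepsilon=\sqrt{\log r/r}$ and $\varepsilon=\sqrt{d/r}$, respectively. For $d>r$, use the trivial bound $m^r$. ∎

## 7. Closures and cuts: proof of Theorem 3

### (a) Upper bounds

Take $E=V(D)$. Let $Z$ consist of the indicator vectors of the weakly connected vertex sets of size at most $\ell$, together with their negatives. We show by induction that every induced subgraph $D'$ on $s$ vertices satisfies
$$|Y(C(D'))|\le2^{s/\ell}. \tag{5}$$

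Write $Y=Y(C(D'))$, and assume $|Y|\ge2$. Call an arc $uv$ *tight* if $y_u=y_v$ for all $y\in Y$. Call the weak components of the spanning subgraph of tight arcs *blocks*. Each $y\in Y$ is constant on each block. A block is *free* if this constant takes both values as $y$ ranges over $Y$.

The indicator of a free block belongs to $L(C(D'))$. Every difference of members of $Y$ is a signed sum of at most $s$ such indicators. By Lemma 5, some free block $K$ has more than $\ell$ vertices.

If $y=1$ on $K$, then $y=1$ on all vertices reachable from $K$. If $y=0$ on $K$, then $y=0$ on all vertices that can reach $K$. Each alternative defines a face that is a point times the closure polytope of an induced subgraph on fewer than $s-\ell$ vertices. Hence $|Y|\le2\cdot2^{(s-\ell)/\ell}$, which proves (5).

In general $|Z|\le2(n+1)^\ell$. By Lemma 4, (2) and (5),
$$\log\sigma_d(C(D))\le n/\ell+O(d\ell\log n).$$
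Take $\ell=\lceil\sqrt{n/\log n}\,\rceil$.

A connected set of size $j$ is the vertex set of a walk with $2j-2$ steps in the underlying graph. So if the maximum degree is at most 3, then $|Z|\le2n\,9^\ell$, and
$$\log\sigma_d(C(D))\le n/\ell+O(d(\ell+\log n)).$$
Take $\ell=\lceil\sqrt n\,\rceil$. ∎

### Two standard reductions

**Products.** In a 0/1 minimization, a term $-\gamma x_ux_v$ with $\gamma>0$ can be replaced by $-\gamma y$, where $y$ is a new variable with $y\le x_u$ and $y\le x_v$. The unique best choice is $y=x_ux_v$.

**Degrees.** A vertex of degree $g>3$ can be replaced by a directed cycle of $g$ copies, each receiving one of its arcs. The new closure polytope is linearly isomorphic to the old one. Doing this everywhere gives maximum degree at most 3 and $O(|V|+|A|)$ vertices.

### (b) Lower bound

This is a one-parameter version of the doubling mechanism of [ALM]. For $x,x'\in\{0,1\}^t$, put
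$$\theta_i(x)=2^{-i}+\sum_{j<i}2^{-j}x_j,\qquad w_i=2^{-(t+4)i},$$
$$F_\lambda(x,x')=\sum_{i=1}^t w_i\Big[x_i\big(\theta_i(\mathbf 1-x')-\lambda\big)+x_i'\big(\lambda-\theta_i(x)\big)\Big].$$
Given $b\in\{0,1\}^t$, let $\lambda=2^{-t-1}+\sum_j2^{-j}b_j$. We claim that $(b,\mathbf 1-b)$ is the unique minimizer of $F_\lambda$.

Let $(x,x')$ first differ from $(b,\mathbf 1-b)$ at index $i$. The terms before $i$ agree. The $i$-th term equals $w_i(x_i'-x_i)(\lambda-\theta_i(b))$. The last factor is at least $2^{-t-1}$ if $b_i=1$, and at most $-2^{-t-1}$ if $b_i=0$. So the $i$-th term is larger at $(x,x')$ by at least $2^{-t-1}w_i$.

Each bracket has absolute value at most 2. The later terms can therefore recover at most
$$4\sum_{j>i}w_j<8w_{i+1}=2^{-t-1}w_i.$$
This proves the claim.

The function $F_\lambda$ has $t(t-1)$ quadratic terms, all with negative constant coefficients. The product reduction gives an acyclic digraph on $t^2+t$ vertices, with costs affine in $\lambda$ and $2^t$ distinct unique minimizers. By Lemma 4, its closure polytope has $\sigma_2\ge2^t$. The degree reduction gives the same bound with maximum degree 3 and $O(t^2)$ vertices. ∎

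### (c) Minimum cuts

An isolated internal node prevents uniqueness, so we may assume there are $O(m)$ nodes. Let $x$ be the indicator of the source side, with $x_s=1$ and $x_t=0$. The capacity of the cut is
$$\sum_{vw}u_{vw}(x_v-x_vx_w).$$
For each arc between internal nodes, replace the coefficient $-u_{vw}$ of the quadratic term by $-u_{vw}-\eta$. At a parameter point with a unique minimum cut, that cut remains the unique minimizer for small $\eta>0$.

Apply the two reductions. They give a digraph of maximum degree at most 3 on $O(m)$ vertices. Its costs lie in a subspace of dimension at most $k+2$. Distinct unique minimum cuts give distinct unique minimizers. Lemma 4 and part (a) bound their number by $2^{O(\sqrt m)}$. ∎
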